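\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ddc}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\ho}{\hat{\omega}}
\newcommand{\tio}{\tilde{\omega}}
\newcommand{\uo}{\underline{\omega}}
\newcommand{\uu}{\underline{u}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Collapsing of Ricci-flat K\"ahler metrics at several scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

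\begin{abstract}
We study the Ricci-flat K\"ahler metrics on a Calabi-Yau manifold as their class varies in a cone generated by finitely many semiample classes. We show that they extend continuously to the boundary of the cone, both as currents and locally uniformly on a Zariski open set. This answers two questions of Tosatti for such cones. Along a subsequence, the collapse follows a tower of fibrations, with an independent scale for each step. We determine the leading term of the metric and the pointed Gromov-Hausdorff limit at every scale.
\end{abstract}

\maketitle

\section{Introduction}

A Calabi-Yau manifold is a compact connected K\"ahler manifold $X$ with $c_1(X)=0$ in $H^2(X,\RR)$. By Yau's theorem \cite{Y1}, each K\"ahler class $\alpha$ on $X$ contains exactly one Ricci-flat K\"ahler metric $\omega_\alpha$. It satisfies
\begin{equation}\label{cy}
\omega_\alpha^n=\Big(\int_X\alpha^n\Big)\mu,
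\end{equation}
where $n=\dim X$ and $\mu$ is a smooth probability volume form independent of $\alpha$.

A basic problem is to describe $\omega_\alpha$ as $\alpha$ approaches the boundary of the K\"ahler cone. Tosatti \cite[Questions 1.3 and 1.5]{To3} poses it as follows.
\begin{enumerate}
\item[(Q1)] Does $\alpha\mapsto\omega_\alpha$ extend to a continuous map from the nef cone to the space of closed positive currents?
\item[(Q2)] How regular are the limits, and does the convergence hold in a stronger topology away from a small set?
\end{enumerate}
We call a $(1,1)$-form on $X$ \emph{semiample} if it is the pullback of a K\"ahler form by a holomorphic map to a compact K\"ahler space, and we use the same word for its class. K\"ahler classes and first Chern classes of semiample line bundles are examples. What is known about a limit class $\alpha$ can be summarized in three cases.
\begin{itemize}
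\item If $\int_X\alpha^n>0$, both questions have positive answers, for every sequence of K\"ahler classes tending to $\alpha$ \cite{To1,BEGZ,CT}.
\item If $\int_X\alpha^n=0$ and $\alpha$ is semiample, the metrics collapse onto the base of a fibration along every \emph{ray} $\alpha+t\beta$, with $\beta$ a fixed K\"ahler class. After work of Gross-Wilson \cite{GW} and Song-Tian \cite{ST} on surfaces, Tosatti \cite{To2} proved weak convergence. Away from the singular fibers, Tosatti-Weinkove-Yang \cite{TWY2} proved $C^0$ convergence, and Hein-Tosatti \cite{HT1,HT2} proved smooth convergence (see \cite{GTZ} for torus fibers). The Gromov-Hausdorff limit was identified in \cite{STZ,Sz}.
\item For other ways of approaching a semiample class, (Q1) can fail. Filip-Tosatti \cite{FT} found two sequences of ample classes on a K3 surface, tending to the same class, with different weak limits. For sequences of the second kind in their example, $C^0$ convergence can fail on every Zariski open set \cite{Cao}, \cite[Section 3.1]{To3}.
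\end{itemize}
As Li-Tosatti point out \cite[Section 1.1]{LT}, most of the estimates for rays are lost when the path is changed.

The classes in the counterexample are obtained by iterating an automorphism, and they lie in no polyhedral subcone of the nef cone. Our main result is that inside a polyhedral cone of semiample classes, the path does not matter.

\begin{theorem}\label{main}
Let $\beta_1,\dots,\beta_N$ be semiample forms on a Calabi-Yau manifold $X$. Let $\Pi$ be the convex cone generated by their classes, and suppose that $\Pi$ contains a K\"ahler class. Then there is a dense Zariski open set $X_\Pi\subset X$ with the following properties.
\begin{enumerate}
\item[(i)] The map $\alpha\mapsto\omega_\alpha$ extends to all of $\Pi$. Each $\omega_\alpha$ is a closed positive current with bounded potentials which is smooth on $X_\Pi$. The extension is continuous in the weak topology on $X$ and in the $C^0_{\rm loc}(X_\Pi)$ topology.
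\item[(ii)] For each compact $K\subset X_\Pi$ there is a constant $C$ such that, for all $s_1,\dots,s_N\geq0$ and $\alpha=\sum s_a[\beta_a]$,
$$C^{-1}\sum_a s_a\beta_a\leq\omega_\alpha\leq C\sum_a s_a\beta_a\quad\text{on }K.$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Questions (Q1) and (Q2) have positive answers, in the sense of Theorem \ref{main}, on every Calabi-Yau manifold whose nef cone is generated by finitely many semiample classes. This includes every smooth anticanonical divisor in a Fano manifold of dimension at least four.
\end{corollary}

Theorem \ref{main} follows from a finer result. When the coefficients $s_a$ tend to zero at different rates, the fibers of the limiting fibration degenerate in their turn, and so on. To describe this, define a \emph{tower} to be a sequence
$$X=Y_k\xrightarrow{\ \pi_k\ }Y_{k-1}\longrightarrow\cdots\longrightarrow Y_1\xrightarrow{\ \pi_1\ }Y_0=\{\text{point}\}$$
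of surjective holomorphic maps with connected fibers between normal compact K\"ahler spaces. Write $f_j:X\to Y_j$ for the compositions, and put $m_j=\dim Y_j$ and $d_j=m_j-m_{j-1}$. We allow $d_j=0$. Fix a K\"ahler form $\vt_j$ on each $Y_j$. We omit pullback symbols throughout. A sequence of K\"ahler classes $\alpha_i$ is \emph{admissible} if
\begin{equation}\label{adm}
\alpha_i=\sum_{j=1}^k t_{j,i}[\theta_{j,i}],\qquad t_{j,i}>0,\qquad \frac{t_{j+1,i}}{t_{j,i}}\to0,
\end{equation}
where the $\theta_{j,i}$ are smooth closed $(1,1)$-forms on $Y_j$ with
$$(1-\ve_i)\vt_j\leq\theta_{j,i}\leq(1+\ve_i)\vt_j,\qquad\ve_i\to0.$$
No relation between the different ratios $t_{j+1,i}/t_{j,i}$ is assumed. We show in Lemma \ref{reduction} that every sequence of K\"ahler classes in $\Pi$ has a subsequence which is admissible for some tower.

Let $D_j\subset Y_j$ be the union of the singular set of $Y_j$ and the critical values of $f_j$, and put
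$$X^\circ=X\setminus\bigcup_j f_j^{-1}(D_j),\qquad U_j=f_j(X^\circ).$$
For $y\in U_j$ the fiber $X_y=f_j^{-1}(y)$ is a Calabi-Yau manifold, on which $\mu$ induces a conditional probability volume form $\mu_y$. For $y\in U_{j-1}$ the fiber $F_y=U_j\cap\pi_j^{-1}(y)$ is a connected manifold of dimension $d_j$, in general noncompact. On $F_y$ we consider the equation
\begin{equation}\label{limit}
\kappa_y^{d_j}=c_j\,(f_j)_*\mu_y,\qquad \kappa_y=\vt_j|_{F_y}+\ddc\rho>0,\qquad \rho\in C^\infty\cap L^\infty,
\end{equation}
where $c_j=\int_{F_y}\vt_j^{d_j}$. This is the twisted K\"ahler-Einstein equation of \cite{ST,To2} for the fibration of $X_y$ given by $f_j$.

\begin{theorem}\label{asymp}
For each $j$ and each $y\in U_{j-1}$, equation \eqref{limit} has a unique solution $\kappa_y$, and it depends continuously on $y$. Let $\kappa_j$ be any continuous semipositive $(1,1)$-form on $U_j$ which restricts to $\kappa_y$ on every $F_y$. Then for every admissible sequence,
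$$\big|\omega_{\alpha_i}-\tio^{(i)}\big|_{\tio^{(i)}}\to0,\qquad\text{where}\quad\tio^{(i)}=\sum_{j=1}^k t_{j,i}\,\kappa_j,$$
uniformly on compact subsets of $X^\circ$.
\end{theorem}

The error is measured in the collapsing metric, so each of the terms $t_{j,i}\kappa_j$ is detected. Each also appears as a geometric limit.

\begin{theorem}\label{gh}
Let $\alpha_i$ be admissible, $x\in X^\circ$, $1\leq j\leq k$ and $y=f_{j-1}(x)$. Then in the pointed Gromov-Hausdorff topology,
$$\big(X,\ t_{j,i}^{-1}\omega_{\alpha_i},\ x\big)\longrightarrow\big(\CC^{m_{j-1}}\times\overline{F_y},\ (0,f_j(x))\big),$$
where $\CC^{m_{j-1}}$ is flat and $\overline{F_y}$ is the metric completion of $(F_y,\kappa_y)$.
\end{theorem}

For a ray we have $k=2$. Theorem \ref{asymp} is then the result of \cite{TWY2}, and the two cases of Theorem \ref{gh} are due to \cite{STZ} and \cite{TZ}. We know of no earlier treatment of nested fibrations with singular fibers, even for threefolds. For example, let $X\subset(\PP^1)^4$ be a general hypersurface of degree $(2,2,2,2)$, and take the classes $\sum t_aH_a$ with $t_1\gg t_2\gg t_3\gg t_4$. Then $X$ is fibered over $\PP^1$ in elliptic K3 surfaces. The limit at the scale $t_1$ is the base curve. At the scale $t_2$ it is the product of $\CC$ with the collapsed limit of a K3 fiber, and at the scale $t_3$ it is the product of $\CC^2$ with a flat elliptic curve. Nested limits of this kind also occur in string theory \cite{LLW}.

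For projective $X$, the Morrison-Kawamata cone conjecture predicts a rational polyhedral cone of nef classes which meets every $\mathrm{Aut}(X)$-orbit in the ample cone. Whenever such a cone exists and consists of semiample classes, as for K3 surfaces \cite{St}, our theorems describe every sequence of ample classes, up to subsequences and isometries. Semiampleness of rational nef classes is the subject of the recent preprint \cite{OAI}, which we do not use. We stress that our convergence is in $C^0$ only. We do not know whether the smooth convergence proved for rays in \cite{HT2} holds along general sequences, and we obtain no rate.

We now describe the proof. For a ray, one compares $\omega_\alpha$ with a smooth semi-Ricci-flat form. That form is not available here. The classes of the fibers $X_y$ degenerate, and $X_y$ meets the singular fibers of the later steps of the tower. We also have no bounds on the derivatives of $\kappa_y$ with respect to $y$.

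In Section \ref{secprel} we split the K\"ahler potential into one piece for each scale, by averaging it along the fibers. We use the Aubin-Mabuchi energy as the average, because its complex Hessian is the fiber mean of the quotient metric, up to a small error. In Section \ref{secbounds} we bound the pieces and the metric by induction along the tower. This extends the Schwarz lemma argument of \cite{ST,To2}.

Sections \ref{secpot} and \ref{sectrace} contain a second induction. A sharp upper bound for the trace of the first $j-1$ terms of $\tio$ forces the volume forms of the fibers to converge. This identifies the $j$th piece of the potential up to an error $o(t_j)$. We must then prove the sharp trace bound for the $j$th term, against a curvature error of order $t_j^{-1}$. We absorb this error by adding to the trace a large multiple of a potential which is $o(t_j)$. This technique, and the passage from trace and determinant bounds to closeness of metrics, are due to Tosatti-Weinkove-Yang \cite[Section 7]{TWY1}, \cite{TWY2}. To find a suitable potential without a reference metric on the fibers, we compare $\omega_\alpha$ with a second Ricci-flat metric, in which only the scale $t_j$ has been changed. The unknown smaller scales then cancel. The derivative of the potential along the ray plays a similar role in \cite{TWY2}.

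Theorem \ref{gh} is proved in Section \ref{secgh}, and Theorem \ref{main} and Corollary \ref{cor} in Section \ref{secproofs}.

\section{Preliminaries}\label{secprel}

\subsection{Towers and notation}
Until Section \ref{secproofs} we fix a tower, the forms $\vt_j$ and an admissible sequence, and we usually drop the index $i$. Put $p_j=n-m_j$, $t_{k+1}=0$, $\vt_0=0$, and
$$\ho_j=\sum_{l\leq j}t_l\theta_l,\qquad \sigma_j=\sum_{l>j}t_l\theta_l,\qquad \ho=\ho_k,\qquad \omega=\omega_{\alpha_i}=\ho+\ddc\vp.$$
The form $\vt_k$ is a K\"ahler metric on $X$, and $\vt_l\leq C\vt_j$ for $l\leq j$. We write $\Delta=\tr_\omega\ddc$.

All estimates are for large $i$, with constants independent of $i$. For semipositive forms, $\gamma\asymp\gamma'$ means $C^{-1}\gamma'\leq\gamma\leq C\gamma'$, and $\gamma=(1+o(1))\gamma'$ is likewise a pair of inequalities. An estimate holds \emph{locally over $U_j$} if it is uniform on $f_j^{-1}(K)$ for each compact $K\subset U_j$. Such a set contains whole fibers of $f_j$, so in general it is not contained in $X^\circ$. An estimate which holds locally over $U_{j-1}$ also holds locally over $U_j$. We are free to multiply all the $t_l$ by a common factor depending on $i$.

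For $y\notin D_j$ the fiber $f_j^{-1}(y)$ is a connected manifold of dimension $p_j$. Hence
$$Y_j\setminus U_j=D_j\cup\{y:\dim(f_j^{-1}(y)\setminus X^\circ)\geq p_j\},$$
which is analytic by Remmert's theorems. For $y\in U_j$, the set $X_y\cap X^\circ$ is dense, connected and Zariski open in $X_y$. It follows that $\pi_j:U_j\to U_{j-1}$ is a surjective submersion with connected fibers $F_y=f_j(X_y\cap X^\circ)$. The measure $\mu_j=(f_j)_*\mu$ is a smooth positive volume form on $U_j$, and its conditional measure on $F_y$ is $(f_j)_*\mu_y$. The number $c_j$ is finite, positive and independent of $y$, because
$$c_j\int_{X_b}\vt_k^{p_j}=\int_{X_y}\vt_j^{d_j}\wedge\vt_k^{p_j}\qquad(b\in F_y)$$
and both integrals are cohomological. If $d_j=0$, then $F_y$ is a point and $c_j=1$.

Near any point of $U_j$ there are \emph{adapted coordinates} $(z_1,\dots,z_j)$, with $z_l\in\CC^{d_l}$, such that $(z_1,\dots,z_l)$ are coordinates on $U_l$. Suppose $\gamma_l$ is a fixed continuous semipositive form on $U_l$, positive on the fibers of $\pi_l$, and let $\gamma_l'$ be its $dz_l\wedge d\bar z_l$ block. Since $t_l/t_r\to0$ for $r<l$, the Cauchy-Schwarz inequality gives
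\begin{equation}\label{block}
\sum_{l\leq j}t_l\gamma_l=(1+o(1))\sum_{l\leq j}t_l\gamma_l'\asymp\sum_{l\leq j}t_l\,\ddc|z_l|^2.
\end{equation}

\subsection{Three known estimates}\label{known}
(a) \emph{The uniform estimate.} Let $K\subset U_j$ be compact, $y\in K$ and $A>0$. Let $\theta$ and $\theta+\ddc u$ be K\"ahler forms on $X_y$ with
$$\theta\leq A\vt_k,\qquad(\theta+\ddc u)^{p_j}\leq A\Big(\int_{X_y}\theta^{p_j}\Big)\mu_y.$$
Then $\operatorname{osc}u\leq C(K,A)$. This is the estimate of \cite{EGZ,DPa}, in the explicit form of \cite[Theorem A]{DGG}. The constant there depends only on the dimension, on $A$, and on constants $a,C'>0$ such that $\int e^{-a(v-\sup v)}d\mu_y\leq C'$ for all $A\vt_k$-plurisubharmonic functions $v$ on $X_y$. Tian's proof of the latter bound \cite{Ti} is uniform for $y\in K$, since the family is smooth.

(b) \emph{The Chern-Lu inequality} \cite{Y2}. If $\gamma$ is the pullback of a K\"ahler metric with bisectional curvature bounded above, then since $\omega$ is Ricci-flat,
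\begin{equation}\label{chernlu}
\Delta\log\tr_\omega\gamma\geq-A\tr_\omega\gamma
\end{equation}
wherever $\gamma\neq0$, with $A$ depending only on the curvature bound. This applies to $\vt_j$ on all of $X$, because $Y_j$ is covered by finitely many charts in which $\vt_j$ is the restriction of an ambient K\"ahler metric.

(c) \emph{Local regularity.} A plurisubharmonic function with bounded Laplacian, whose Monge-Amp\`ere measure has a smooth positive density, is smooth \cite{BD}. Its derivatives satisfy interior bounds in terms of these data and its supremum norm, by \cite{Wa} and Schauder theory.

\subsection{Volumes}
For $y\in U_j$ put $v_j=\int_{X_y}\omega^{p_j}=\int_{X_y}\sigma_j^{p_j}$. This does not depend on $y$. We have $v_k=1$ and $\omega^n=v_0\mu$.

\begin{lemma}\label{volumes}
For $0\leq j\leq k$ and $0\leq e\leq m_j$,
\begin{gather}
v_j=(1+o(1))\,p_j!\prod_{l>j}\frac{c_l\,t_l^{d_l}}{d_l!},\label{vol1}\\
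\vt_j^{m_j-e}\wedge\sigma_j^{p_j+e}\leq C\,t_{j+1}^e\,v_j\,\vt_k^n\quad\text{on }X.\label{vol2}
\end{gather}
\end{lemma}

\begin{proof}
We may replace each $\theta_l$ by $\vt_l$. Consider a monomial $\prod_{l>j}(t_l\vt_l)^{e_l}$ of degree $p_j$. Its restriction to $X_y$ vanishes unless all the numbers $N_l=\sum_{j<r\leq l}(d_r-e_r)$ are nonnegative, since $\vt_{j+1},\dots,\vt_l$ come from $Y_l$. Its coefficient is
$$\prod_{l>j}t_l^{e_l}=\prod_{l>j}t_l^{d_l}\prod_{j<l<k}\Big(\frac{t_{l+1}}{t_l}\Big)^{N_l}.$$
So the monomial with $e_l=d_l$ dominates all the others, and by Fubini's theorem $\int_{X_y}\prod_{l>j}\vt_l^{d_l}=\prod_{l>j}c_l$. This gives \eqref{vol1}. For $j<k$, the same count with $d_{j+1}+e$ in place of $d_{j+1}$ gives \eqref{vol2}. For $j=k$ it is trivial.
\end{proof}

\subsection{Averaging along the fibers}
Fix $j$ and write $m=m_j$, $p=p_j$. At a point $x$ over $U_j$, let $\omega^H$ be the restriction of $\omega$ to the orthogonal complement of $\ker df_j$. We regard it as a metric on $T_{f_j(x)}U_j$. Thus $\tr_\omega\gamma=\tr_{\omega^H}\gamma$ for every $(1,1)$-form $\gamma$ on $U_j$. Define a function $G_j$ over $U_j$ and a K\"ahler form $\uo_j$ on $U_j$ by
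\begin{equation}\label{defG}
\omega^p|_{X_y}=v_jG_j\,\mu_y,\qquad \uo_j=\frac{(f_j)_*\omega^{p+1}}{(p+1)v_j}=\int_{X_y}\omega^H\,G_j\,d\mu_y.
\end{equation}
The last equality follows by computing the fiber integral with horizontal lifts. Note that $\int G_j\,d\mu_y=1$, that $G_0=1$, and that $\uo_k=\omega$.

Let $\gamma$ be a positive $(1,1)$-form on $U_j$, and let $\lambda_1,\dots,\lambda_m$ be its eigenvalues with respect to $\omega^H$. Since $v_0\mu=\omega^n=\binom nm(\omega^H)^m\wedge\omega^p$, we have
\begin{equation}\label{Glambda}
G_j=J(\gamma)\,\lambda_1\cdots\lambda_m,\qquad J(\gamma)=\frac{v_0\,\mu_j}{\binom nm v_j\,\gamma^m}.
\end{equation}
Consequently the eigenvalues of $G_j\omega^H$ with respect to $\gamma$ are
\begin{equation}\label{adj}
J(\gamma)\prod_{s\neq r}\lambda_s,\qquad r=1,\dots,m.
\end{equation}
By \eqref{block} and \eqref{vol1}, $J(\ho_j)\asymp1$ locally on $U_j$.

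Next we take the Aubin-Mabuchi energy of $\vp$ along the fibers:
$$E_j(y)=\frac1{(p+1)v_j}\sum_{r=0}^p\int_{X_y}\vp\;\omega^r\wedge\ho^{p-r},\qquad y\in U_j.$$
This is the average of $\vp$ against a probability measure on $X_y$, and $E_k=\vp$. As in the usual curvature formula for the Deligne pairing, the sum telescopes when we differentiate:
\begin{equation}\label{ddE}
\ddc E_j=\frac{(f_j)_*(\omega^{p+1}-\ho^{p+1})}{(p+1)v_j}=\uo_j-\ho_j-R_j,\qquad R_j=\frac{(f_j)_*\sigma_j^{p+1}}{(p+1)v_j}.
\end{equation}
The case $e=1$ of \eqref{vol2} bounds the trace of $R_j$, so $0\leq R_j\leq Ct_{j+1}\vt_j$ locally on $U_j$. The piece of the potential at the scale $t_j$ is the function
$$u_j=\frac{\vp-E_{j-1}}{t_j}\quad\text{on }f_{j-1}^{-1}(U_{j-1}).$$
By \eqref{ddE} it satisfies
\begin{equation}\label{ddu}
t_j\,\ddc u_j=\omega-\uo_{j-1}-\sigma_{j-1}+R_{j-1}.
\end{equation}

\subsection{The limit equation}
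The following is a standard integration by parts, carried out on the smooth manifold $X_y$.

\begin{lemma}\label{unique}
Let $y\in U_{j-1}$ and $d=d_j>0$. Let $\rho,\rho'$ be bounded smooth functions on a dense Zariski open set $F\subset F_y$, and suppose that $T=\vt_j+\ddc\rho$ and $T'=\vt_j+\ddc\rho'$ are positive. Then $\int_FT^s\wedge\vt_j^{d-s}=c_j$ for $0\leq s\leq d$. If $T^d=T'^d$, then $\rho-\rho'$ is constant.
\end{lemma}

\begin{proof}
The pullbacks of $\rho,\rho'$ extend to bounded $\vt_j$-plurisubharmonic functions on $X_y$. Their Bedford-Taylor products \cite{BT} put no mass on proper analytic subsets, and have cohomological total mass. Wedging with $\vt_k^{p_j}$ gives the first claim. If $T^d=T'^d$, then integrating $(\rho-\rho')(T'^d-T^d)\wedge\vt_k^{p_j}$ by parts gives
$$\sum_{s=0}^{d-1}\int_{X_y}\sqrt{-1}\,\partial(\rho-\rho')\wedge\overline\partial(\rho-\rho')\wedge T^s\wedge T'^{d-1-s}\wedge\vt_k^{p_j}=0.$$
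Hence $d(\rho-\rho')=0$ on $F$, which is connected.
\end{proof}

\section{Estimates on the potential and the metric}\label{secbounds}

In this section we show that each piece $u_j$ is bounded and that $\omega$ is comparable to $\ho$. The lower bound at the scale $t_j$ holds on whole fibers of $f_{j-1}$, including the points where $f_j$ is singular. This is what allows the induction to continue.

\begin{proposition}\label{bounds}
For $1\leq j\leq k$ we have:
\begin{enumerate}
\item[(i)] $|u_j|\leq C$, locally over $U_{j-1}$;
\item[(ii)] $\ho_j\leq C\omega$, locally over $U_{j-1}$;
\item[(iii)] $G_j\leq C$ and $\uo_j\asymp\ho_j$, locally over $U_j$.
\end{enumerate}
In particular $\omega\asymp\ho$ on compact subsets of $X^\circ$.
\end{proposition}

\begin{proof}
We argue by induction on $j$. For $j=0$ the inequalities in (ii) and (iii) are trivial. Assume them for $j-1$.

On a fiber $X_y$ with $y\in U_{j-1}$, put $\theta=t_j^{-1}\sigma_{j-1}|_{X_y}$. Then $0<\theta\leq C\vt_k$, and $\theta+\ddc u_j=t_j^{-1}\omega|_{X_y}$. The normalized volume form of this metric is $G_{j-1}\mu_y\leq C\mu_y$. By Section \ref{known}(a), the oscillation of $u_j$ on $X_y$ is bounded, locally uniformly in $y$. Since $u_j$ has average zero for a probability measure on $X_y$, we obtain (i).

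For (ii), let $h=t_j\tr_\omega\vt_j$. By induction, $t_j\tr_\omega\vt_{j-1}\leq C$ locally over $U_{j-1}$. Since $\uo_{j-1}\geq0$ and $\sigma_{j-1}\geq\frac12t_j\vt_j$, equation \eqref{ddu} gives
$$-t_j\Delta u_j\geq\tfrac12h-C.$$
Let $\zeta\in C_c^\infty(U_{j-1})$ with $0\leq\zeta\leq1$. Then $t_j\Delta\log\zeta\geq-C\zeta^{-2}$ where $\zeta>0$. With $A$ as in \eqref{chernlu}, the function
$$Q=\log h-(2A+2)u_j+2\log\zeta$$
satisfies $t_j\Delta Q\geq h-C\zeta^{-2}$ where $\zeta^2h>0$. So $\zeta^2h\leq C$ at a maximum of $Q$, and by (i) the same bound holds everywhere. Together with the induction hypothesis, this proves (ii).

Finally take $\gamma=\ho_j$ in \eqref{Glambda} and \eqref{adj}. By (ii) the $\lambda_r$ are bounded above, so $G_j\leq C$ and $G_j\omega^H\leq C\ho_j$. Also $\omega^H\geq C^{-1}\ho_j$. Averaging as in \eqref{defG} gives (iii).
\end{proof}

\section{Convergence of the potentials}\label{secpot}

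We will prove the following statement by induction on $j$.

\medskip
\noindent$(*)_j$ \emph{For $l\leq j$, the metrics $\kappa_y$ with $y\in U_{l-1}$ exist and depend continuously on $y$. For every admissible sequence, the form $\tio_j=\sum_{l\leq j}t_l\kappa_l$ satisfies}
$$\tr_\omega\tio_j\leq m_j+o(1)\quad\text{\emph{locally over }}U_j.$$

The statement $(*)_0$ is empty. By \eqref{block}, the choice of the extensions $\kappa_l$ does not matter, and $\tio_j\asymp\ho_j$ locally. We first show that the one-sided bound in $(*)_j$ determines the fiber averages.

\begin{lemma}\label{pinch}
Assume $(*)_j$. Then, locally uniformly for $y\in U_j$,
$$\int_{X_y}|G_j-1|\,d\mu_y\to0\qquad\text{and}\qquad\uo_j=(1+o(1))\,\tio_j.$$
\end{lemma}

\begin{proof}
We may assume that $m=m_j>0$. By \eqref{limit}, $\kappa_1^{d_1}\wedge\dots\wedge\kappa_j^{d_j}=c_1\cdots c_j\,\mu_j$. Hence \eqref{block} and \eqref{vol1} give
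$$\tio_j^m=(1+o(1))\,m!\prod_{l\leq j}\frac{c_l\,t_l^{d_l}}{d_l!}\;\mu_j=(1+o(1))\frac{v_0}{\binom nm v_j}\,\mu_j.$$
That is, $J(\tio_j)\to1$. Let $\lambda_r$ be the eigenvalues of $\tio_j$ with respect to $\omega^H$. By $(*)_j$ we have $\sum\lambda_r\leq m+o(1)$. The arithmetic-geometric mean inequality and \eqref{Glambda} then give $G_j\leq1+o(1)$. As $\int G_j\,d\mu_y=1$, the first claim follows.

In particular $\prod\lambda_r\to1$ in $\mu_y$-measure. The only point of the compact set $\{\lambda_r\geq0,\ \sum\lambda_r\leq m\}$ where the product equals $1$ is $(1,\dots,1)$. Therefore each $\lambda_r$ tends to $1$ in measure, locally uniformly in $y$. The eigenvalues \eqref{adj} are thus bounded and tend to $1$ in measure. The second claim now follows from \eqref{defG}.
\end{proof}

\begin{proposition}\label{potential}
Assume $(*)_{j-1}$ and $d_j>0$. There is a continuous function $\rho_j$ on $U_j$, depending only on the tower and on $\vt_j$, such that for every admissible sequence
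$$u_j\to\rho_j\quad\text{locally over }U_j.$$
On each $F_y$ the function $\rho_j$ solves \eqref{limit}, and $\kappa_y=\vt_j|_{F_y}+\ddc\rho_j|_{F_y}$ depends continuously on $y$.
\end{proposition}

\begin{proof}
Normalize $t_j=1$, so that $t_{j+1}\to0$. Write $d=d_j$, $q=p_j$ and $p=p_{j-1}=d+q$.

\emph{Step 1: compactness.} Let $\uu=E_j-E_{j-1}$, a function on $U_j$. Its values are averages of $u_j$. So by Proposition \ref{bounds}(i) it is bounded on $F_y$, locally uniformly in $y\in U_{j-1}$. For $j<k$ we have $u_j-\uu=t_{j+1}u_{j+1}$, and for $j=k$ we have $u_j=\uu$. In either case
\begin{equation}\label{close}
|u_j-\uu|\leq Ct_{j+1}\quad\text{locally over }U_j.
\end{equation}
By \eqref{ddE} and Proposition \ref{bounds}(iii), on the fibers $F_y$ we have
\begin{equation}\label{chi}
\chi:=\theta_j+\ddc\uu=\uo_j-R_j\asymp\vt_j,
\end{equation}
locally uniformly on $U_j$.

Let $y_i\to y$ in $U_{j-1}$. In adapted coordinates, the restrictions of $\uu$ to $F_{y_i}$ are bounded and have locally bounded Laplacian. After passing to a subsequence, they converge locally uniformly in these coordinates to a bounded function $\rho$ on $F_y$. The current $T=\vt_j+\ddc\rho$ satisfies the bounds \eqref{chi}.

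\emph{Step 2: the mixed volume forms.} For $0\leq r\leq p$, define a measure on $F_y$ by
$$P_r=\frac1{c_j\binom pd}\sum_{s=0}^d\binom rs\binom{p-r}{d-s}\,T^s\wedge\vt_j^{d-s}.$$
We claim that for all $\eta\in C_c^\infty(U_j)$,
\begin{equation}\label{mixed}
\frac1{v_{j-1}}\int_{X_{y_i}}\eta\;\omega^r\wedge\ho^{p-r}\longrightarrow\int_{F_y}\eta\,dP_r.
\end{equation}
The argument follows the derivation of the limit equation in \cite{To2}. On the part of $X_{y_i}$ over $U_j$, we have
$$\ho=\theta_j+\sigma_j,\qquad\omega=\chi+\sigma_j+\ddc(u_j-\uu).$$
Integrating by parts,
\begin{multline*}
\int_{X_{y_i}}\eta\,\big(\omega^r-(\chi+\sigma_j)^r\big)\wedge\ho^{p-r}\\
=\sum_{s=0}^{r-1}\int_{X_{y_i}}(u_j-\uu)\,\ddc\eta\wedge\omega^s\wedge(\chi+\sigma_j)^{r-1-s}\wedge\ho^{p-r}.
\end{multline*}
On the support of $\eta$ we have $\pm\ddc\eta\leq C\ho$ and $0\leq\chi+\sigma_j\leq C\ho$. By \eqref{close}, the right side is therefore bounded in absolute value by
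$$Ct_{j+1}\sum_s\int_{X_{y_i}}\omega^s\wedge\ho^{p-s}\leq Ct_{j+1}v_{j-1}.$$

Now expand $(\chi+\sigma_j)^r\wedge(\theta_j+\sigma_j)^{p-r}$ on $X_{y_i}$. Terms of degree greater than $d$ in $(\chi,\theta_j)$ vanish. A term of degree $d-e$, with $e\geq1$, is at most $C\vt_j^{d-e}\wedge\sigma_j^{q+e}$. Wedging with $\vt_{j-1}^{m_{j-1}}\leq C\vt_j^{m_{j-1}}$ and using \eqref{vol2}, we see that it contributes $O(t_{j+1}v_j)$. The terms of degree $d$ can be integrated along the fibers of $f_j$, and give
$$v_j\sum_s\binom rs\binom{p-r}{d-s}\int_{F_{y_i}}\eta\;\chi^s\wedge\theta_j^{d-s}.$$
By \eqref{vol1}, $v_{j-1}=(1+o(1))\binom pd c_jv_j$. By \eqref{chi}, we may replace $\theta_j$ by $\vt_j$ and $\chi$ by $\vt_j+\ddc\uu$, with error $o(1)$ in the integrals. Bedford-Taylor products are continuous under locally uniform convergence of potentials, so \eqref{mixed} follows.

\emph{Step 3: the limit is unique.} Take $r=p$ in \eqref{mixed}. The left side is $\int\eta\,G_{j-1}\,d\mu_{y_i}$, which tends to $\int\eta\,d\mu_y$ by Lemma \ref{pinch}. Hence $T^d=c_j(f_j)_*\mu_y$. By Section \ref{known}(c), $\rho$ is smooth, so it solves \eqref{limit}. Lemma \ref{unique} determines $\rho$ up to a constant, and therefore determines $T$ and the $P_r$.

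By Lemma \ref{unique} and Vandermonde's identity, each $P_r$ has total mass $1$. So do the measures $v_{j-1}^{-1}\omega^r\wedge\ho^{p-r}$ on $X_{y_i}$. By \eqref{mixed}, for each $\delta>0$ these measures have mass at least $1-\delta$ over some fixed compact subset of $U_j$, for large $i$. The functions $u_j$ are uniformly bounded on $X_{y_i}$, and they converge uniformly to $\rho$ over such compact sets. We may therefore pass to the limit in the identity
$$\sum_r\frac1{v_{j-1}}\int_{X_{y_i}}u_j\,\omega^r\wedge\ho^{p-r}=0,$$
which holds by the definition of $E_{j-1}$. We get $\sum_r\int\rho\,dP_r=0$, and this fixes the constant.

Thus $\rho$ does not depend on the subsequence, on the points $y_i$, or on the admissible sequence. Define $\rho_j$ by $\rho_j|_{F_y}=\rho$. We have shown that $\uu(b_i)\to\rho_j(b)$ whenever $b_i\to b$ in $U_j$, and the same holds along subsequences. It follows that $\rho_j$ is continuous and that $\uu\to\rho_j$ locally uniformly. By \eqref{close}, $u_j\to\rho_j$ locally over $U_j$.

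Finally, the bounds \eqref{chi} and Section \ref{known}(c) give locally uniform $C^3$ bounds for $\rho_j$ along the fibers $F_y$. Since $\rho_j$ is continuous, so are its second derivatives along the fibers.
\end{proof}

\section{Convergence of the trace of the metric}\label{sectrace}

We now complete the inductive step.

\begin{proposition}\label{trace}
$(*)_{j-1}$ implies $(*)_j$.
\end{proposition}

\begin{proof}
If $d_j=0$, then $U_j\cong U_{j-1}$ and $t_j\tr_\omega\kappa_j=o(1)$ by Proposition \ref{bounds}, so there is nothing to prove. Let $d=d_j>0$. Proposition \ref{potential} provides the metrics $\kappa_y$. It remains to show that $t_j\tr_\omega\kappa_j\leq d+o(1)$ locally over $U_j$. Fix $b\in U_j$ and $0<\delta<1/2$. By compactness it is enough to find a neighborhood of $b$, independent of $i$, over which
\begin{equation}\label{goal}
t_j\tr_\omega\kappa_j\leq(1+\delta)(d+6\delta)+o(1).
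\end{equation}

\emph{Step 1: a local reference metric.} Choose coordinates $(z',z'')$ centered at $b$, where $z'$ are coordinates on $U_{j-1}$ and $z''\in\CC^d$. We may assume that they are defined near the sets $W_r=\{|z'|\leq r,\ |z''|\leq1\}$, for $r\leq1$. If $j=1$, the variable $z'$ is absent. We freeze the limit potential on the central fiber, and put
$$\varrho(z',z'')=\rho_j(0,z''),\qquad\gamma=\vt_j+\ddc\varrho+\Lambda\,\ddc|z'|^2.$$
The function $\varrho$ is smooth, and $\gamma$ restricts to $\kappa_{\pi_j(b)}$ on $\{z'=0\}$. So for some large $\Lambda$ and small $r_0$, the form $\gamma$ is a K\"ahler metric near $W_{r_0}$. Let $h=t_j\tr_\omega\gamma$. By Proposition \ref{bounds}(ii) and \eqref{chernlu}, over $W_{r_0}$ we have
\begin{equation}\label{hbounds}
0<h\leq C_0,\qquad t_j\Delta\big(h-(C_0+2)|z''|^2\big)\geq-C_1,\qquad t_j\Delta|z'|^2=o(1),
\end{equation}
for some constants $C_0,C_1>0$. The last bound uses $t_j/t_{j-1}\to0$.

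\emph{Step 2: a second Ricci-flat metric.} Choose $0<\ve<1$ so small that
$$\frac n\ve\Big(1-(1-\ve)^{d/n}\Big)\leq d+\delta.$$
Replace $t_j$ by $(1-\ve)t_j$ in \eqref{adm}, and leave everything else unchanged. This is another admissible sequence, whose associated objects we mark with a star. By \eqref{cy}, the ratio $(\omega^*)^n/\omega^n$ is the constant $v_0^*/v_0$, which tends to $(1-\ve)^d$ by \eqref{vol1}. The arithmetic-geometric mean inequality gives
\begin{equation}\label{amgm}
\tr_\omega\omega^*\geq n(1-\ve)^{d/n}-o(1)\quad\text{on }X.
\end{equation}
Over $W_{r_0}$, define
$$\Psi=\frac{(1-\ve)u_j^*-u_j}{\ve}+\varrho.$$
Proposition \ref{potential} applies to both sequences, with the same limit $\rho_j$. Hence
\begin{equation}\label{Psilimit}
\Psi\to\varrho-\rho_j\quad\text{uniformly}.
\end{equation}
This limit is continuous and vanishes on $\{z'=0\}$.

Now subtract the identities \eqref{ddu} for the two sequences:
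$$t_j\,\ddc\big((1-\ve)u_j^*-u_j\big)=\omega^*-\omega+\ve t_j\theta_j-(\uo_{j-1}^*-\uo_{j-1})+(R_{j-1}^*-R_{j-1}).$$
Here we used $\sigma_{j-1}-\sigma_{j-1}^*=\ve t_j\theta_j$, in which the scales $t_l$ with $l>j$ have cancelled. The two sequences have the same form $\tio_{j-1}$. So by Lemma \ref{pinch} and the bound on $R_{j-1}$, each of the last two brackets lies between $\pm o(1)\ho_{j-1}$. Their traces with respect to $\omega$ are therefore $o(1)$. Using \eqref{amgm} and \eqref{hbounds}, we obtain
\begin{equation}\label{Psilap}
t_j\Delta\Psi=\frac{\tr_\omega\omega^*-n}{\ve}+t_j\tr_\omega(\theta_j+\ddc\varrho)+o(1)\geq h-d-\delta-o(1).
\end{equation}

\emph{Step 3: the maximum principle.} Put $L=C_1/\delta$. By \eqref{Psilimit} we can fix $r\leq r_0$ so small that $L|\Psi|\leq\delta$ over $W_r$ for large $i$. On the compact set $f_j^{-1}(W_r)$ consider
$$Q=h+L\Psi-(C_0+2)\Big(\frac{|z'|^2}{r^2}+|z''|^2\Big).$$
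Over the boundary of $W_r$ we have $Q<-1$, while over $b$ we have $Q\geq-\delta$. So $Q$ attains its maximum at an interior point. There, by \eqref{hbounds} and \eqref{Psilap},
$$0\geq t_j\Delta Q\geq-C_1+L(h-d-\delta)-o(1).$$
Thus $h\leq d+2\delta+o(1)$ at this point, and $Q\leq d+3\delta+o(1)$ everywhere. It follows that
$$h\leq d+4\delta+o(1)+(C_0+2)\Big(\frac{|z'|^2}{r^2}+|z''|^2\Big).$$
Hence $h\leq d+6\delta$ over a fixed neighborhood of $b$, for large $i$.

At $b$, the forms $\kappa_j$ and $\gamma$ agree on the tangent space of the fiber of $\pi_j$. So for some large $C$, the inequality $\kappa_j<(1+\delta)\gamma+C\vt_{j-1}$ holds at $b$, and by continuity near $b$. Since $t_j\tr_\omega\vt_{j-1}=o(1)$, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asymp}]
By Proposition \ref{trace}, $(*)_k$ holds. The metrics $\kappa_y$ therefore exist and are continuous in $y$, and they are unique by Lemma \ref{unique}. Since $U_k=X^\circ$ and $\uo_k=\omega$, Lemma \ref{pinch} with $j=k$ gives $\omega=(1+o(1))\tio_k$ on compact subsets of $X^\circ$.
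\end{proof}

\section{Rescaled limits}\label{secgh}

In this section we prove Theorem \ref{gh}. Theorem \ref{asymp} only controls the metric on compact subsets of $X^\circ$, so we have to show that the rest of $X$ creates no extra points and no shortcuts. As in \cite{GTZ,STZ}, we use volume comparison for the first issue and logarithmic cutoff functions for the second.

Fix $x$, $j$ and $y=f_{j-1}(x)$, and put $m=m_{j-1}$. Normalize $t_j=1$, so that $t_l\to\infty$ for $l<j$. We identify K\"ahler forms with Riemannian metrics, and write $\dist_i$ and $B_i$ for the distance and the balls of $\omega$. Choose adapted coordinates $z=(z_1,\dots,z_{j-1})$ on $U_{j-1}$, centered at $y$, such that the block $\kappa_l'$ is Euclidean at the center for each $l<j$. Set
$$w=\big(\sqrt{t_l}\,z_l\big)_{l<j}\in\CC^m,\qquad V_R=f_{j-1}^{-1}\{|w|<R\},\qquad\mm_i=\Big(\prod_{l<j}t_l^{d_l}\Big)\mu.$$
If $j=1$, then $V_R=X$. The measure $\mm_i$ is a constant multiple of the Riemannian measure. For fixed $R$, the tubes $V_R$ shrink to $X_y$. By Proposition \ref{bounds}(ii) and \eqref{block}, on $V_R$ we have
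\begin{equation}\label{tube}
|dw|_\omega\leq C,\qquad\vt_j\leq C\omega,
\end{equation}
with $C$ independent of $R$ once $i$ is large. In particular $B_i(x,R)\subset V_{CR}$.

Choose a smooth trivialization of $f_{j-1}$ near $X_y$ which is the identity on $X_y$. Composing it with $w\mapsto z$, we get diffeomorphisms
$$\iota_i:\{|w|<R\}\times X_y\to V_R$$
for every $R$ and large $i$. Then $\iota_i^*\mm_i$ converges uniformly to a positive constant multiple of $dw\otimes\mu_y$, where $dw$ denotes Lebesgue measure. Let
$$M=\CC^m\times(X_y\cap X^\circ),\qquad Z=\CC^m\times F_y,\qquad\Phi=(\mathrm{id},f_j):M\to Z.$$
Give $Z$ the product $g_Z$ of the Euclidean metric and $\kappa_y$. By Theorem \ref{asymp} and \eqref{block},
\begin{equation}\label{tensor}
\iota_i^*\omega\to\Phi^*g_Z\quad\text{locally uniformly on }M.
\end{equation}

\begin{lemma}\label{cutoff}
Given $R,\delta>0$ and a compact set $K\subset U_j$, there is $\eta\in C_c^\infty(U_j)$ with $0\leq\eta\leq1$ and $\eta=1$ on $K$, such that
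$$\limsup_{i\to\infty}\int_{V_R}|\nabla\eta|_\omega\,d\mm_i\leq\delta.$$
\end{lemma}

\begin{proof}
Gluing local generators of the ideal of $Y_j\setminus U_j$, as in \cite[Lemma 2.1]{DP}, we obtain a smooth function $\psi\leq0$ on $U_j$ which tends to $-\infty$ along $Y_j\setminus U_j$ and satisfies $\ddc\psi\geq-C\vt_j$. By \eqref{tube}, $\Delta\psi\geq-C$ on the part of $V_{2R}$ over $U_j$.

Let $\phi:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Define $H$ by $H''=(\phi')^2$ and $H=0$ on $(-\infty,-2]$. For large $L$ put
$$\eta=\phi(\psi/L),\qquad\xi=H(\psi/L)-H(0).$$
Both extend smoothly to $X$. Since $0\leq H'\leq C$, on $V_{2R}$ we have
$$\Delta\xi\geq|\partial\eta|^2_\omega-C/L,\qquad|\xi|\leq C\min(1,|\psi|/L).$$
Let $\zeta\geq0$ be a smooth function of $w$ which equals $1$ on $V_R$ and has compact support in $V_{2R}$. Since $w$ is holomorphic, \eqref{tube} gives $|\Delta\zeta|\leq C_R$. Multiplying by $\zeta$ and integrating by parts,
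$$\limsup_{i\to\infty}\int_{V_R}|\partial\eta|^2_\omega\,d\mm_i\leq\frac{C_R}L+C_R\int_{X_y}\min(1,|\psi|/L)\,d\mu_y.$$
The function $\psi$ is finite almost everywhere on $X_y$, so the right side tends to $0$ as $L\to\infty$. We conclude by the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gh}]
For $\xi_1,\xi_2\in M$, put $\dist_\infty(\xi_1,\xi_2)=\dist_Z(\Phi\xi_1,\Phi\xi_2)$.

\emph{Step 1: the upper bound for distances.} The map $\Phi$ is a surjective submersion with connected fibers. So a path in $Z$ can be lifted piecewise to $M$, and the lifted pieces can be joined inside fibers of $\Phi$, where $\Phi^*g_Z$ vanishes. By \eqref{tensor},
\begin{equation}\label{upper}
\limsup_{i\to\infty}\dist_i(\iota_i\xi_1,\iota_i\xi_2)\leq\dist_\infty(\xi_1,\xi_2).
\end{equation}
Also by \eqref{tensor}, the maps $\iota_i$ are locally uniformly Lipschitz with respect to any fixed smooth metric on $M$.

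\emph{Step 2: density.} Fix $R,\delta>0$. The ball $B_i(x,1)$ contains the image under $\iota_i$ of a fixed neighborhood of $(0,x)$, so its $\mm_i$-measure is bounded below. By the Bishop-Gromov inequality, every ball of radius $\delta$ centered in $B_i(x,R)$ has measure at least some $c(R,\delta)>0$. All these balls lie in a fixed tube $V_{R'}$. Since $\mu_y(X_y\setminus X^\circ)=0$, there is a compact set $K\subset M$ with $\mm_i(V_{R'}\setminus\iota_iK)<c(R,\delta)$ for large $i$. Hence every point of $B_i(x,R)$ lies within distance $\delta$ of $\iota_iK$.

\emph{Step 3: the lower bound for distances.} Fix $\xi_1,\xi_2\in M$ and $0<\delta<1$. Choose relatively compact neighborhoods $A_1,A_2$ of these points, whose images under $\iota_i$ and under $\Phi$ have diameter at most $\delta$. The sets $\iota_iA_1$ and $\iota_iA_2$ lie in some ball $B_i(x,R)$, with $R$ fixed, and their measures are bounded below. The segment inequality \cite[Theorem 2.11]{CC} therefore has the following consequence. For every bounded Borel function $g\geq0$, there is a minimizing geodesic $\Gamma$ from $\iota_iA_1$ to $\iota_iA_2$ with
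\begin{equation}\label{segment}
\int_\Gamma g\leq C_2\int_{V_{R'}}g\,d\mm_i.
\end{equation}
Here $R'$ is chosen with $B_i(x,2R)\subset V_{R'}$, and $C_2$ is independent of $i$ and $g$. By Lemma \ref{cutoff}, choose $\eta$ equal to $1$ on $\iota_iA_1$ for large $i$, and with $C_2\int_{V_{R'}}|\nabla\eta|_\omega\,d\mm_i\leq\delta/2$.

Let $\mathsf r$ be a smooth retraction onto $F_y$ of a neighborhood of $F_y$ in $U_j$. For large $i$, the map
$$\Phi_i=(w,\ \mathsf r\circ f_j):V_{R'}\cap\{\eta>0\}\to Z$$
is defined, and by \eqref{tube} the operator norm $\|d\Phi_i\|$ is bounded independently of $i$. We also have $\Phi_i\circ\iota_i\to\Phi$ locally uniformly. By \eqref{block}, $\Phi_i^*g_Z=(1+o(1))\tio_j$. So Theorem \ref{asymp} shows that $\|d\Phi_i\|\leq1+o(1)$ on the part of the domain lying in any fixed compact subset of $X^\circ$. The remaining part has arbitrarily small measure. Hence the function
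$$g_i=(\|d\Phi_i\|-1)_+\,\mathbf 1_{\{\eta>0\}}$$
satisfies $\int_{V_{R'}}g_i\,d\mm_i\to0$.

Apply \eqref{segment} to $g=|\nabla\eta|_\omega+g_i$. For large $i$ we get a geodesic $\Gamma$ with $\int_\Gamma g\leq\delta$. It starts at a point where $\eta=1$, so it stays in $\{\eta>0\}$. The length of $\Phi_i(\Gamma)$ then exceeds that of $\Gamma$ by at most $\delta$. Therefore
$$\dist_\infty(\xi_1,\xi_2)\leq\dist_i(\iota_i\xi_1,\iota_i\xi_2)+5\delta+o(1).$$
As $\delta$ is arbitrary, this and \eqref{upper} give $\dist_i(\iota_i\xi_1,\iota_i\xi_2)\to\dist_\infty(\xi_1,\xi_2)$.

By Gromov's theorem, every subsequence of $(X,\omega,x)$ has a further subsequence converging to a complete space $Z'$. By the Arzel\`a-Ascoli theorem, we may assume that the maps $\iota_i$ converge to a map $M\to Z'$. By Steps 1 and 3, it descends to a distance preserving map $Z\to Z'$. Its image is dense by Step 2. So $Z'$ is the completion of $Z$, and the base point is $\Phi(0,x)$.
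\end{proof}

\begin{remark}
The intermediate scales are also covered. Suppose that $s/t_j\to0$ and $t_{j+1}/s\to0$. Insert a second copy of $Y_j$ into the tower, with the form $\vt_j$ and the scale $s$, and replace $\theta_j$ by $\theta_j-(s/t_j)\vt_j$. Theorem \ref{gh} then shows that $(X,s^{-1}\omega,x)$ converges to $\CC^{m_j}$.
\end{remark}

\section{Proofs of the main results}\label{secproofs}

It remains to pass from towers to the cone $\Pi$. Write $\beta_a=g_a^*\omega_{Z_a}$, with $g_a:X\to Z_a$. For $I\subset\{1,\dots,N\}$, let $f_I:X\to Y_I$ be the Stein factorization of $(g_a)_{a\in I}:X\to\prod_{a\in I}Z_a$. If $I\subset I'$, then $f_I$ factors through $f_{I'}$.

The pullback of a K\"ahler class by a finite map of compact complex spaces is K\"ahler (see \cite[Section 3]{GK}). Indeed, one adds to the pulled back form a small multiple of $\ddc\psi$, where $\psi$ is glued from local strictly plurisubharmonic functions by a partition of unity on the target. So for any positive numbers $b_a$, there is a smooth function $\psi$ on $Y_I$ such that $\sum_{a\in I}b_a\beta_a+\ddc\psi$ is a K\"ahler form on $Y_I$.

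Let $X_\Pi$ be the set of points $x$ such that, for every $I$, the point $f_I(x)$ is a smooth point of $Y_I$ and a regular value of $f_I$, and the form $\sum_{a\in I}\beta_a$ has rank $\dim Y_I$ at $x$. This is a dense Zariski open set.

\begin{lemma}\label{reduction}
Let $\alpha_i=\sum_as_{a,i}[\beta_a]$ be K\"ahler classes, with $s_{a,i}\geq0$. Then a subsequence is admissible for a tower consisting of spaces $Y_I$. For this tower $X_\Pi\subset X^\circ$, and $\ho\asymp\sum_as_{a,i}\beta_a$ on compact subsets of $X_\Pi$.
\end{lemma}

\begin{proof}
After passing to a subsequence, the set $I$ of indices with $s_{a,i}>0$ is independent of $i$, and the ratios of these coefficients converge in $[0,\infty]$. Divide $I$ into groups $I_1,\dots,I_k$ of coefficients of comparable size, in decreasing order. Choose scales $t_j$ so that $s_a/t_j$ has a finite positive limit for $a\in I_j$. Then $t_{j+1}/t_j\to0$.

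Let $J_j=I_1\cup\dots\cup I_j$ and $Y_j=Y_{J_j}$. Since $\alpha_i$ is K\"ahler, the map $(g_a)_{a\in I}$ has no positive dimensional fiber, and so $Y_k=X$. Define
$$b_{a,j}=1\quad(a\in J_{j-1}),\qquad b_{a,j}=\frac1{t_j}\Big(s_a-\sum_{l>j}t_l\Big)\quad(a\in I_j).$$
These numbers have positive limits $b_{a,j}^\infty$, and
$$\sum_as_a\beta_a=\sum_jt_j\sum_{a\in J_j}b_{a,j}\beta_a.$$
Choose K\"ahler forms $\vt_j=\sum_{a\in J_j}b_{a,j}^\infty\beta_a+\ddc\psi_j$ on $Y_j$, and put
$$\theta_j=\vt_j+\sum_{a\in J_j}(b_{a,j}-b_{a,j}^\infty)\beta_a.$$
Since $\beta_a\leq C\vt_j$ for $a\in J_j$, the sequence is admissible. By the definition of $X_\Pi$, it is contained in $X^\circ$, and $\vt_j\asymp\sum_{a\in J_j}\beta_a$ on its compact subsets. This gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First we prove (ii) for K\"ahler classes. If it failed on some compact set $K$, there would be a sequence of coefficients along which the best constant tends to infinity. This contradicts Lemma \ref{reduction} and Proposition \ref{bounds}.

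For (i), subdivide $\Pi$ into simplicial cones spanned by classes $[\beta_a]$. This gives continuous functions $s_a\geq0$ on $\Pi$ with $\alpha=\sum_as_a(\alpha)[\beta_a]$. Let $\alpha\in\Pi$, and let $\alpha_i\in\Pi$ be K\"ahler classes tending to $\alpha$. If $\alpha=0$, then $\omega_{\alpha_i}\to0$ weakly because the masses tend to zero, and locally uniformly on $X_\Pi$ by (ii).

Suppose that $\alpha\neq0$, and apply Lemma \ref{reduction} to any subsequence, with the coefficients $s_a(\alpha_i)$. Then $I_1=\{a:s_a(\alpha)>0\}$, and we may take $t_1=1$. So the space $Y_1$ depends only on $\alpha$, and we may choose the form $\vt_1\in\alpha$ depending only on $\alpha$. By Theorem \ref{asymp},
$$\omega_{\alpha_i}\to\kappa_1=\vt_1+\ddc\rho_1\quad\text{in }C^0_{\rm loc}(X_\Pi),$$
and $\kappa_1$ is smooth there. Moreover $\omega_{\alpha_i}=\ho+\ddc u_1$, where $\ho\to\vt_1$ uniformly on $X$. By Propositions \ref{bounds} and \ref{potential}, the functions $u_1$ are uniformly bounded on $X$ and converge almost everywhere to $\rho_1$. Hence $\omega_{\alpha_i}$ converges weakly on $X$ to the closed positive current $\vt_1+\ddc\rho_1$, whose potential is bounded.

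The set $U_1$ may depend on the subsequence. However, by Lemma \ref{unique} the solutions of \eqref{limit} on two such sets agree on their intersection. So the limit depends only on $\alpha$, and the whole sequence converges to it. We call it $\omega_\alpha$. For K\"ahler $\alpha$ this agrees with the old notation, as one sees from the constant sequence.

The K\"ahler classes are dense in $\Pi$, and both topologies are metrizable on the sets in question. A diagonal argument now shows that the extension is continuous on $\Pi$. Finally, (ii) extends to all classes in $\Pi$ by continuity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion is Theorem \ref{main}, with $\Pi$ the nef cone. Let $X$ be a smooth anticanonical divisor in a Fano manifold $W$ of dimension at least four. By the Lefschetz theorem, restriction identifies $H^{1,1}(X,\RR)$ with $H^2(W,\RR)$. By a theorem of Koll\'ar \cite{Ko}, it identifies the two nef cones. By the cone and base point free theorems, the nef cone of $W$ is generated by finitely many semiample line bundles.
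\end{proof}

\begin{thebibliography}{99}
\bibitem{BT} Bedford, E., Taylor, B.A. {\em A new capacity for plurisubharmonic functions}, Acta Math. {\bf 149} (1982), 1--40.
\bibitem{BD} B\l ocki, Z., Dinew, S. {\em A local regularity of the complex Monge-Amp\`ere equation}, Math. Ann. {\bf 351} (2011), 411--416.
\bibitem{BEGZ} Boucksom, S., Eyssidieux, P., Guedj, V., Zeriahi, A. {\em Monge-Amp\`ere equations in big cohomology classes}, Acta Math. {\bf 205} (2010), 199--262.
\bibitem{Cao} Cao, J. {\em The Archimedean height pairing for differential forms on degeneration of Riemann surfaces}, arXiv:2603.04802.
\bibitem{CC} Cheeger, J., Colding, T.H. {\em Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. {\bf 144} (1996), 189--237.
\bibitem{CT} Collins, T.C., Tosatti, V. {\em K\"ahler currents and null loci}, Invent. Math. {\bf 202} (2015), 1167--1198.
\bibitem{DPa} Demailly, J.-P., Pali, N. {\em Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. {\bf 21} (2010), 357--405.
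\bibitem{DP} Demailly, J.-P., P\u aun, M. {\em Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. {\bf 159} (2004), 1247--1274.
\bibitem{DGG} Di Nezza, E., Guedj, V., Guenancia, H. {\em Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. {\bf 25} (2023), arXiv:2003.08178.
\bibitem{EGZ} Eyssidieux, P., Guedj, V., Zeriahi, A. {\em A priori $L^\infty$-estimates for degenerate complex Monge-Amp\`ere equations}, Int. Math. Res. Not. (2008), Art. ID rnn070.
\bibitem{FT} Filip, S., Tosatti, V. {\em Canonical currents and heights for K3 surfaces}, Camb. J. Math. {\bf 11} (2023), arXiv:2103.02095.
\bibitem{GK} Graf, P., Kirschner, T. {\em Finite quotients of three-dimensional complex tori}, Ann. Inst. Fourier {\bf 70} (2020), arXiv:1701.04749.
\bibitem{GTZ} Gross, M., Tosatti, V., Zhang, Y. {\em Collapsing of abelian fibred Calabi-Yau manifolds}, Duke Math. J. {\bf 162} (2013), 517--551.
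\bibitem{GW} Gross, M., Wilson, P.M.H. {\em Large complex structure limits of K3 surfaces}, J. Differential Geom. {\bf 55} (2000), 475--546.
\bibitem{HT1} Hein, H.-J., Tosatti, V. {\em Higher-order estimates for collapsing Calabi-Yau metrics}, Camb. J. Math. {\bf 8} (2020), 683--773.
\bibitem{HT2} Hein, H.-J., Tosatti, V. {\em Smooth asymptotics for collapsing Calabi-Yau metrics}, Comm. Pure Appl. Math. {\bf 78} (2025), arXiv:2102.03978.
\bibitem{Ko} Koll\'ar, J. Appendix to Borcea, C. {\em Homogeneous vector bundles and families of Calabi-Yau threefolds. II}, Proc. Sympos. Pure Math. {\bf 52}, Part 2, Amer. Math. Soc., 1991, 83--91.
\bibitem{LLW} Lee, S.-J., Lerche, W., Weigand, T. {\em Emergent strings from infinite distance limits}, arXiv:1910.01135.
\bibitem{LT} Li, Y., Tosatti, V. {\em On the collapsing of Calabi-Yau manifolds and K\"ahler-Ricci flows}, J. Reine Angew. Math. {\bf 800} (2023), arXiv:2107.00836.
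\bibitem{OAI} OpenAI, {\em Numerical semiampleness of nef adjoint classes on compact K\"ahler manifolds}, preprint, October 2026, github.com/openai/math.
\bibitem{ST} Song, J., Tian, G. {\em The K\"ahler-Ricci flow on surfaces of positive Kodaira dimension}, Invent. Math. {\bf 170} (2007), 609--653.
\bibitem{STZ} Song, J., Tian, G., Zhang, Z. {\em Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow}, arXiv:1904.08345.
\bibitem{St} Sterk, H. {\em Finiteness results for algebraic K3 surfaces}, Math. Z. {\bf 189} (1985), 507--513.
\bibitem{Sz} Sz\'ekelyhidi, G. {\em Gromov-Hausdorff limits of collapsing Calabi-Yau fibrations}, arXiv:2505.14939.
\bibitem{Ti} Tian, G. {\em On K\"ahler-Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$}, Invent. Math. {\bf 89} (1987), 225--246.
\bibitem{To1} Tosatti, V. {\em Limits of Calabi-Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. {\bf 11} (2009), 755--776.
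\bibitem{To2} Tosatti, V. {\em Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. {\bf 84} (2010), 427--453.
\bibitem{To3} Tosatti, V. {\em Ricci-flat metrics on Calabi-Yau manifolds}, Proceedings of the ICM 2026, arXiv:2509.25607.
\bibitem{TWY1} Tosatti, V., Weinkove, B., Yang, X. {\em Collapsing of the Chern-Ricci flow on elliptic surfaces}, Math. Ann. {\bf 362} (2015), 1223--1271.
\bibitem{TWY2} Tosatti, V., Weinkove, B., Yang, X. {\em The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits}, Amer. J. Math. {\bf 140} (2018), 653--698.
\bibitem{TZ} Tosatti, V., Zhang, Y. {\em Infinite-time singularities of the K\"ahler-Ricci flow}, Geom. Topol. {\bf 19} (2015), 2925--2948.
\bibitem{Wa} Wang, Y. {\em On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. {\bf 19} (2012), 939--946.
\bibitem{Y1} Yau, S.-T. {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.
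\bibitem{Y2} Yau, S.-T. {\em A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. {\bf 100} (1978), 197--203.
\end{thebibliography}

\end{document}
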